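# Uniform boundedness of rational preperiodic points of $z^d+c$ for $d\ge 4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every number field $K$ and every $d\ge4$, we prove unconditionally that the number of $K$-rational preperiodic points of $z^d+c$ is bounded independently of $c\in K$. The proof extends to other families, including $g(z)+c$ for every polynomial $g$ of odd degree at least 5. Over $\mathbb Q$ we obtain sharp results when $d\ge4$ is a power of 2.

## 1. Introduction

For a polynomial $f$ over a number field $K$, let $\operatorname{Per}(f,K)\subset\operatorname{PrePer}(f,K)$ be its periodic and preperiodic points in $K$. We do not count $\infty$. Morton and Silverman [MS1] conjectured that $\#\operatorname{PrePer}(f,K)$ is bounded in terms of $\deg f\ge2$ and $[K:\mathbb Q]$. The standard test case is $z^d+c$ with $K$ fixed.

### Previous results

This summary is from memory, as I could not search the literature.

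* The general unconditional bounds depend on the number $s$ of bad places. Call and Goldstine [CG] gave an exponential bound for $z^2+c$. Benedetto [Be] proved $O(s\log s)$ for polynomials.
* Doyle and Poonen [DP] proved uniform boundedness for $z^d+c$ over function fields. Over number fields they proved it for points of bounded eventual period.
* Looper [Lo] proved uniform boundedness for $z^d+c$ over a fixed number field **assuming the $abc$ conjecture** when $d\ge5$, and assuming a higher-dimensional generalization of it when $d\le4$. Panraksa [Pa] and Doyle–Hindes [DH] obtained finer results for large $d$, also under $abc$.
* The case where $d$ is odd and $K$ has a real place is elementary, since $z^d+c$ is then monotone. Ingram [In] treated subfamilies $c=\phi(t)$ unconditionally, for suitably generic $\phi$ with several poles.
* Hutz [Hu] conjectured that for even $d\ge4$ and $c\in\mathbb Q$, no rational cycle has length greater than 2.

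To my knowledge, no unconditional bound independent of $c$ was known for any even $d$, even over $\mathbb Q$.

### New results

**Theorem A.** *Let $K$ be a number field and $d\ge4$.*

1. *There is a constant $B(d,K)$ such that $\#\operatorname{PrePer}(z^d+c,K)\le B(d,K)$ for all $c\in K$.*
2. *If $d\ge5$, then for all but finitely many $c\in K$, the set $\operatorname{PrePer}(z^d+c,K)$ is empty or equals $\mu_d(K)\,y$ for a fixed point $y$.*

**Theorem B.** *Let $K$ be a number field, let $g\in K[z]$ have degree $d\ge2$, and let $k\ge1$. Put*
$$e=(d-1)k/\gcd(d,k).$$
*Suppose that $e\ge3$ and that either*

* *(a) $g\in K[z^r]$ for some $r\ge3$, or*
* *(b) $e$ is even.*

*Then $\#\operatorname{PrePer}(g+t^k,K)$ is bounded independently of $t\in K$.*

This covers $g(z)+c$ for every $g$ of odd degree at least 5. It also covers $z^3+t^2$ and $z^2+t^8$.

**Theorem C.** *Let $4\mid d$, $c\in\mathbb Q$ and $f=z^d+c$.*

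1. *We have $\#\operatorname{Per}(f,\mathbb Q)\le 2\prod_{p\mid d}(p-1)\le d/2$.*
2. *If $d$ is a power of 2, then $f$ has at most 2 rational periodic points and at most 4 rational preperiodic points. Both bounds are attained for $d=4$.*
3. *If $d\ge8$ is a power of 2, then*
$$\operatorname{PrePer}(f,\mathbb Q)=\begin{cases}\{0,\pm1\}&\text{if }c\in\{0,-1\},\\ \{\pm y\}&\text{if }c=y-y^d\ne0\text{ with }y\in\mathbb Q,\\ \varnothing&\text{otherwise.}\end{cases}$$

In particular, Hutz's conjecture on cycle lengths holds for $d=4,8,16,\dots$.

We do not prove the full Morton–Silverman conjecture. The constants in Theorems A and B depend on $K$ rather than only on its degree, and we do not settle the full families $z^2+c$ and $z^3+c$.

### The idea

Benedetto's trick, as refined by Faber [Fab], traps the filled Julia set at each bad prime in $d$ disks, or in $d^2$ smaller disks. Each preperiodic point gets an address, and the product formula is applied to the difference of two points with the same address. The number of addresses grows with the number of bad primes.

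We continue the subdivision to every depth and keep track of the exact distances. They form a geometric progression whose ratio is a $(d-1)$-th power. So *modulo $d-1$, the valuation of a difference does not depend on the addresses*. Suitable ratios of differences are therefore $(d-1)$-th powers in a fixed number field, however many bad primes there are. They give rational points on a single curve, independent of $c$ and of the period.

At good primes we use the dynamical units of Narkiewicz [Na] and Morton–Silverman [MS2]. Passing from divisibility of valuations to Faltings's theorem is the method of Darmon and Granville [DG]. Ingram [In] applied it to the parameter, whereas we apply it to differences of points.

### Results used

* **(N)** A number field has finitely many elements of bounded height, and $\operatorname{PrePer}(f,K)$ is finite when $\deg f\ge2$ (Northcott).
* **(K)** Given a number field $K$, a finite set $S$ of places containing the infinite ones, and $e\ge1$, there is a finite extension $L/K$ with this property: every $a\in K^\times$ with $e\mid v(a)$ for all $v\notin S$ is an $e$-th power in $L$. This follows from finiteness of the class group and the unit theorem.
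* **(F1)** A curve of geometric genus at least 2 has finitely many points over any number field [F1].
* **(F2)** If $A$ is an abelian variety over a number field $L$, the Zariski closure of any subset of $A(L)$ is a finite union of translates of abelian subvarieties [F2].

Section 6 quotes three further results, needed only for Theorem C.

## 2. Local distances

Let $F$ be a field with a valuation $v:F^\times\to\mathbb Z$. Congruences between elements of $F$ are modulo the maximal ideal. Let $g=\sum a_iz^i$ have degree $d\ge2$, integral coefficients and unit leading coefficient. Put $f=g+c$ with $c\in F$. Call $v$ *bad* if $v(c)<0$, and *good* otherwise. All points in this section lie in $F$.

**Lemma 1.** *Let $v$ be bad and put $\nu=-v(c)/d$.*

1. *Every preperiodic point has valuation $-\nu$. In particular, $\nu\in\mathbb Z$ if such a point exists.*
2. *If $v(d)=0$ and $x\ne y$ are preperiodic, then for some integer $\ell\ge0$,*
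$$v(x-y)=-\nu+\ell(d-1)\nu.$$
3. *If $v(d)=0$, no $d+1$ distinct preperiodic points are mutually equidistant.*

*Proof.* (1) If $v(x)<-\nu$, then $v(f(x))=dv(x)<v(x)$, and the orbit is infinite. If $v(x)>-\nu$, then $v(g(x))>-d\nu$. So $v(f(x))=-d\nu<-\nu$, and the orbit is again infinite.

(2) By (1), $v(x-y)\ge-\nu$. Suppose the inequality is strict, so that $y/x\equiv1$. For $1\le i\le d$, the element
$$\frac{x^i-y^i}{x-y}=x^{i-1}\sum_{j=0}^{i-1}(y/x)^j$$
has valuation at least $-(i-1)\nu$. Equality holds for $i=d$, since the sum is then congruent to $d$. Hence
$$v(f(x)-f(y))=v(x-y)-(d-1)\nu. \tag{2.1}$$
Thus $f(x)$ and $f(y)$ are again distinct preperiodic points, and we may repeat. The valuation cannot drop below $-\nu$, so it equals $-\nu$ after some number $\ell$ of steps.

(3) Given $d+1$ equidistant points, (2.1) lets us apply $f^\ell$ and assume $\ell=0$. For preperiodic $x$, the element $a_dx^d+c=f(x)-\sum_{i<d}a_ix^i$ has valuation greater than $v(c)$. So $(x/y)^d\equiv1$ for all preperiodic $x,y$. The residue field has at most $d$ roots of $X^d-1$, so two of our points satisfy $x/y\equiv1$. This contradicts $\ell=0$. ∎

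**Lemma 2.** *Let $v$ be good and let $\varphi$ be an iterate of $f$. Then preperiodic points are integral, and the following hold.*

1. *If $x\ne y$ are periodic, then $(f(x)-f(y))/(x-y)$ is a unit. If also $g\in F[z^r]$, then $x-\eta y$ is a unit for every $\eta\in\mu_r(F)\setminus\{1\}$.*
2. *If $x_i=\varphi^i(x_0)$ is a cycle of length $q$, then $v(x_i-x_j)$ depends only on $\gcd(i-j,q)$.*
3. *Suppose $\varphi(y_0)=y_0\ne y_1$ and $\varphi(y_i)=y_{i-1}$ for $1\le i\le M$. Then $v(y_i-y_0)$ is nonincreasing in $i$, and $v(y_i-y_j)=v(y_i-y_0)$ for $i>j$.*

*Proof.* If $v(x)<0$, then $v(f(x))=dv(x)$, so the orbit is infinite. For integral $x,y$ we have
$$v(f(x)-f(y))\ge v(x-y). \tag{2.2}$$

(1) The sequence $v(f^j(x)-f^j(y))$ is nondecreasing and periodic, hence constant. If $g\in F[z^r]$, then $X-\eta Y$ divides $(f(X)-f(Y))/(X-Y)$ over the valuation ring.

(2) By (1), $v(x_i-x_j)=\rho(i-j)$ for a function $\rho$ on $\mathbb Z/q$. The ultrametric inequality gives $\rho(ma)\ge\rho(a)$. So $\rho(a)$ depends only on the subgroup generated by $a$.

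(3) Monotonicity follows from (2.2), and it gives $v(y_i-y_j)\ge v(y_i-y_0)$. For the reverse inequality, put $a=i-j$ and apply (2.2) to the finite telescoping sum
$$y_i-y_0=\sum_{m\ge0}\bigl(\varphi^{ma}(y_i)-\varphi^{ma}(y_j)\bigr).\qquad∎$$

## 3. Theorem A for $d\ge5$

Let $f=z^d+c$ with $d\ge4$. Both parts of Theorem A descend from a finite extension, so we assume $\mu_d\subset K$. Finite places are normalized by $v(K^\times)=\mathbb Z$.

If $0$ is preperiodic, then $c$ is an algebraic integer by Lemma 1(1). Also $|c|\le2$ in every complex embedding, since otherwise $|f(z)|>|z|$ whenever $|z|\ge|c|$. By (N), we may discard these finitely many $c$. So we assume that all preperiodic points are nonzero.

For $x,y\in K^\times$ with $x^d\ne y^d$ and for $\eta\in\mu_d$, consider the condition
$$v(x-\eta y)\equiv\min\{v(x),v(y)\}\pmod{d-1}\quad\text{for every finite }v\nmid d. \tag{$*_\eta$}$$

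**Proposition 3.**

1. *If $x\ne y$ are periodic, then $x^d\ne y^d$, and $(*_\eta)$ holds for all $\eta\ne1$.*
2. *If $x$ is preperiodic and $f(x)$ is not periodic, then the orbit of $x$ contains a periodic point $y$ such that $x^d\ne y^d$ and $(*_\eta)$ holds for all $\eta$.*

*Proof.* In both cases $f(x)\ne f(y)$, so $x^d\ne y^d$. Since $\eta y$ is preperiodic, Lemma 1 gives the congruence at bad places. Part (1) now follows from Lemma 2(1).

For (2), let $n$ be the length of the cycle that $x$ enters. If $n=1$, let $y$ be that fixed point. If $n\ge2$, choose $y$ in the cycle with $f^j(x)\ne f^j(y)$ for all $j$. This is possible because $f$ is injective on the cycle, so at most one choice of $y$ fails.

Let $v\nmid d$ be good. If every $x-\eta y$ is a unit, the congruence holds. Otherwise some $x'\in\mu_d\,x$ satisfies $x'\equiv y$. The point $x'$ is preperiodic but not periodic. For integral $a\equiv b$ we have
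$$f(a)-f(b)=(a-b)Q,\qquad Q\equiv db^{d-1}. \tag{3.1}$$

If the cycle consisted of units, (3.1) would show that $f^n$ maps the residue class of $y$ injectively to itself. Every preperiodic point in that class would then be periodic, which is false for $x'$.

So the cycle contains a nonunit. By (3.1), $v(f^{jn}(x')-y)$ strictly increases with $j$ as long as it is finite. The orbit is finite, so $f^{jn}(x)=f^{jn}(x')=y$ for some $j\ge1$. By the choice of $y$, this forces $n=1$, and hence $v(y)>0$.

Let $D=\{z\ne y: v(z-y)>v(y)\}$. For $z\in D$ we have $z/y\equiv1$, so
$$v(f(z)-y)=v(z-y)+(d-1)v(y).$$
Thus $f(D)\subset D$, and no point of $D$ ever reaches $y$. If $v(x)\ge v(y)$, then $v(f(x)-y)=v(x^d-y^d)\ge dv(y)>v(y)$. This puts $f(x)$ in $D$, a contradiction. Hence $v(x)<v(y)$, and $v(x-\eta y)=v(x)$ for all $\eta$. ∎

**Proposition 4.** *Fix distinct $\eta_1,\dots,\eta_4\in\mu_d$. There are only finitely many $c\in K$ for which $f$ has preperiodic points $x,y\in K^\times$ with $x^d\ne y^d$ satisfying $(*_{\eta_1}),\dots,(*_{\eta_4})$.*

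*Proof.* Put $\tau=x/y$ and
$$R(T)=\frac{(T-\eta_1)(T-\eta_2)}{(T-\eta_3)(T-\eta_4)}.$$
Then $d-1$ divides $v(R(\tau))$ for all finite $v\nmid d$. By (K), $\tau$ is the $T$-coordinate of an $L$-point on the curve $Z^{d-1}=R(T)$, where $L$ depends only on $K$ and $d$.

This curve is a cyclic cover of $\mathbb P^1$ of degree $d-1$, totally ramified at four points and unramified elsewhere. Its genus is $d-2\ge2$. By (F1), $\tau$ lies in a finite set independent of $c$.

Let $h$ be the absolute logarithmic height, and let $H$ be its maximum on $\operatorname{PrePer}(f,K)$. Every $z$ in this set satisfies
$$z^d=f(z)-f(y)+\frac{f(x)-f(y)}{\tau^d-1}.$$
The right side is a linear combination of three preperiodic points, with coefficients in a fixed finite set. Hence $dH\le3H+O(1)$, and $H$ is bounded independently of $c$. So $c=f(y)-y^d$ has bounded height, and (N) applies. ∎

Propositions 3(2) and 4 give the following.

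**Corollary 5.** *Let $d\ge4$. For all but finitely many $c\in K$, we have $\operatorname{PrePer}(f,K)=\mu_d\cdot\operatorname{Per}(f,K)$.*

If $d\ge5$, we can choose all four $\eta_i$ different from 1. Propositions 3(1) and 4 then give $\#\operatorname{Per}(f,K)\le1$ for all but finitely many $c$. With Corollary 5, this proves Theorem A(2). Applying (N) to the exceptional $c$ proves Theorem A(1) for $d\ge5$.

## 4. Degree four, and periodic points in Theorem B

For $d=4$, periodic points lead only to a curve of genus one. The next lemma shows that this is enough.

**Lemma 6.** *Let $C$ be a smooth projective geometrically connected curve of genus at least 1 over a number field $L$. Let $\pi\in L(C)$ be nonconstant. There is an integer $B$ such that, whenever $A_1,A_2\subset L^\times$ satisfy $a/b\in\pi(C(L))$ for all $a\in A_1$ and $b\in A_2$, we have $\min(\#A_1,\#A_2)\le B$.*

*Proof.* By (F1), we may assume that $C=E$ is an elliptic curve. Put $U=E\setminus\pi^{-1}\{0,\infty\}$ and
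$$V=\{(P_1,\dots,P_4)\in U^4:\ \pi(P_1)\pi(P_2)=\pi(P_3)\pi(P_4)\}.$$
Since $\pi:U\to\mathbb G_m$ is finite, each coordinate projection $V\to U^3$ is finite.

We claim that the Zariski closure of $V(L)$ in $E^4$ has dimension at most 2. Otherwise, by (F2), it has a geometric component $T$ that is a translate of an abelian threefold. Then $T^\circ=T\cap U^4$ is a three-dimensional closed subvariety of $V$. The projection $T\to E^3$ to the first three coordinates is generically finite. It is therefore an isogeny up to translation, and hence étale.

By Riemann–Hurwitz, $\pi$ has total ramification $2\deg\pi$. At most $2\deg\pi-2$ of this lies over $\{0,\infty\}$, so $\pi$ ramifies at some $P_4\in U(\bar L)$. Choose $P_2,P_3\in U(\bar L)$ so that $\pi(P_3)\pi(P_4)/\pi(P_2)$ is not a branch value of $\pi$.

The projection $T^\circ\to U^3$ to the last three coordinates is finite, hence surjective. So there is a point $(P_1,P_2,P_3,P_4)\in T^\circ$, and $\pi$ is unramified at $P_1$. Writing $\pi_i$ for $\pi$ of the $i$-th coordinate, we have $\pi_1\pi_2/\pi_3=\pi_4$ on $T^\circ$. At our point, the left side has nonzero differential by étaleness, while the right side has zero differential. This contradiction proves the claim.

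Consequently some nonzero polynomial $G(\pi_1,\pi_2,\pi_3)$ vanishes on $V(L)$. For $a,a'\in A_1$ and $b,b'\in A_2$, the identity $(a/b)(a'/b')=(a/b')(a'/b)$ gives
$$G(a/b,\ a'/b',\ a/b')=0.$$
The three arguments are algebraically independent functions of $a,a',b,b'$. Clearing denominators gives a fixed nonzero polynomial vanishing on $A_1^2\times A_2^2$. Its degree bounds $\min(\#A_1,\#A_2)$. ∎

**Proposition 7.** *Under the hypotheses of Theorem B, $\#\operatorname{Per}(g+t^k,K)$ is bounded independently of $t\in K$.*

*Proof.* In case (a), enlarge $K$ to contain a primitive $r$-th root of unity $\zeta$. Fix a finite set $S$ of places, containing the infinite ones, outside which $g$ is integral and $da_d$ is a unit. Put $f=g+t^k$.

Let $v\notin S$ be bad, and suppose $f$ has a preperiodic point in $K$. Then $kv(t)=-d\nu$ with $\nu\in\mathbb Z$, so $k/\gcd(d,k)$ divides $\nu$. By Lemma 1(2),
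$$v(x-y)\equiv-\nu\pmod e\quad\text{for all distinct }x,y\in\operatorname{PrePer}(f,K). \tag{4.1}$$
Take $L$ as in (K) for the exponent $e$. In case (b), enlarge it to work for the exponent 2 as well.

*Case (a).* Let $w,x,y$ be distinct periodic points. Then $w,\zeta x,\zeta^2y$ are preperiodic, and they are distinct because their images are. Since $r\ge3$, Lemma 2(1) shows that their pairwise differences are units at every good $v\notin S$. With (4.1), it follows that both
$$\lambda=\frac{\zeta x-w}{\zeta^2y-w}\qquad\text{and}\qquad1-\lambda=\frac{\zeta^2y-\zeta x}{\zeta^2y-w}$$
are $e$-th powers in $L$.

Apply Lemma 6 to the Fermat curve $X^e+Y^e=1$ and the function $\pi=X^e$. Fix $w$, and divide the other periodic points into two sets $P,P'$ of nearly equal size. Taking $A_1=\zeta P-w$ and $A_2=\zeta^2P'-w$ gives $\#\operatorname{Per}(f,K)\le2B+2$.

*Case (b).* The curve $Y^2=1-X^e$ has genus $e/2-1\ge1$. Let $B$ be the constant of Lemma 6 for this curve and $\pi=X^e$. It suffices to bound the length $n$ of a cycle in $K$.

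Every sufficiently large $n$ has a divisor $q$ of one of the following two kinds. In each case we choose $b\in\mathbb Z/q$ and disjoint sets $I,J\subset\mathbb Z/q$, each with more than $B$ elements.

* If $q$ is a prime at least $2B+4$, take $b=1$ and $I,J\subset\{2,\dots,q-1\}$.
* If $q=p^m$ with $p$ prime, $m\ge3$ and $p^{m-2}>B$, take $b=p$. Let $I$ and $J$ consist of the elements congruent modulo $p^2$ to $1$ and to $1+p$, respectively.

For $i\in I$ and $j\in J$, the elements $i,j,i-b,j-b$ are prime to $q$, and $\gcd(i-j,q)=\gcd(b,q)$.

The iterate $f^{n/q}$ has a cycle $(x_i)$ of length $q$. Put $\psi(z)=(z-x_0)/(z-x_b)$ and $\lambda=\psi(x_i)/\psi(x_j)$. Then
$$\lambda=\frac{(x_i-x_0)(x_j-x_b)}{(x_i-x_b)(x_j-x_0)},\qquad 1-\lambda=\frac{(x_i-x_j)(x_b-x_0)}{(x_i-x_b)(x_j-x_0)}.$$
At good $v\notin S$, Lemma 2(2) shows that $v(\lambda)=0$ and that $v(1-\lambda)$ is even. At bad $v\notin S$, both valuations are divisible by $e$, by (4.1). So $\lambda$ is an $e$-th power in $L$, and $1-\lambda$ is a square in $L$. The sets $\{\psi(x_i):i\in I\}$ and $\{\psi(x_j):j\in J\}$ now contradict Lemma 6. ∎

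Case (a) with $g=z^4$ and $k=1$, together with Corollary 5 and (N), proves Theorem A(1) for $d=4$. **This completes the proof of Theorem A.**

## 5. Preperiodic points in Theorem B

If $e=3$, the hypotheses force $g=a_4z^4+a_0$. Over $K(a_4^{1/3})$, each $g+t^k$ is conjugate to some $z^4+c$, so Theorem A applies. Assume from now on that $e\ge4$.

By Proposition 7, some fixed $N$ is divisible by every period that occurs over $K$. Put
$$\varphi_t=(g+t^k)^{\circ N},\qquad R=12\binom{d+1}{3}+1,\qquad M=Rd+1.$$

**Lemma 8.** *Let $W$ be a smooth projective curve over $\bar K$. Let $t,y\in\bar K(W)$, with $t$ nonconstant, satisfy*
$$\varphi_t^{M+1}(y)=\varphi_t^M(y)\ne\varphi_t^{M-1}(y). \tag{5.1}$$
*Then $W$ has genus at least 2.*

*Proof.* Suppose the genus is at most 1. We apply Section 2 at the places of $\bar K(W)$. The bad places are the poles of $t$, and (4.1) holds at them for the same reason as before.

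The points $y_i=\varphi_t^{M-i}(y)$ are distinct and form a chain as in Lemma 2(3). Put
$$H=\sum_{v\text{ bad}}\nu_v>0,\qquad \Delta_i=\sum_{v\text{ good}}v(y_i-y_0).$$
The product formula and Lemmas 1 and 2 give $H\ge\Delta_1\ge\dots\ge\Delta_M\ge0$. So there is a block of $d+1$ consecutive indices on which $\Delta_i$ varies by at most $H/R$.

For $i>j>l$ in this block, put $\lambda=(y_i-y_j)/(y_i-y_l)$. By Lemma 2(3), $\lambda$ is a unit at all good places. Also $1-\lambda$ has $\Delta_j-\Delta_i\le H/R$ zeros at good places, counted with multiplicity. At bad places, the orders of $\lambda$ and $1-\lambda$ are divisible by $e$. If $\lambda$ is nonconstant, Riemann–Hurwitz in genus at most 1 gives
$$\deg\lambda\le\#\lambda^{-1}\{0,1,\infty\}\le\frac3e\deg\lambda+\frac HR.$$
So $\deg\lambda\le4H/R$, and this also holds if $\lambda$ is constant.

By Lemma 1(3), at each bad place $v$ some triple in the block is not equidistant. By Lemma 1(2), the corresponding $\lambda$ takes one of the values $0,1,\infty$ at $v$ with multiplicity at least $\nu_v$. Summing over $v$ gives
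$$H\le3\sum_{\text{triples}}\deg\lambda\le12\binom{d+1}{3}\frac HR<H,$$
a contradiction. ∎

The plane curve $\varphi_t^{M+1}(y)=\varphi_t^M(y)$ is finite over the $t$-line. By Lemma 8, every geometric component containing a solution of (5.1) has geometric genus at least 2. By (F1), only finitely many $t\in K$ admit a solution $y\in K$ of (5.1). These values of $t$ are handled by (N).

For any other $t$, let $x\in K$ be preperiodic, and let $m$ be minimal such that $\varphi_t^m(x)$ is fixed by $\varphi_t$. If $m\ge M$, then $\varphi_t^{m-M}(x)$ would satisfy (5.1). So $m<M$, and $x$ is a root of $\varphi_t^M-\varphi_t^{M-1}$. There are at most $d^{NM}$ such roots. **This proves Theorem B.** ∎

## 6. Proof of Theorem C

We use the following results. All integer solutions are assumed pairwise coprime.

* **(DM)** For $n\ge3$, the equation $a^n+b^n=2c^n$ implies $|abc|\le1$. For $n\ge4$, the equation $a^n+b^n=c^2$ implies $abc=0$. This is due to Darmon and Merel [DM], with small exponents treated in [Po].
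* **(E)** The only affine rational point on $Y^2=X^3-1$ is $(1,0)$. This is classical.
* **(BEN)** For $n\ge4$, the equation $a^4+b^2=c^n$ implies $abc=0$ [BEN].

Let $4\mid d$, and put $e=d-1$, which is odd. Call a nonzero integer *admissible* if its valuation at every odd prime is divisible by $e$. An odd admissible integer is an $e$-th power.

**Lemma 9.** *Let $u,w$ be coprime odd integers with $u\equiv w\pmod4$. If $u+w$ and $u^2+w^2$ are admissible, then $u=w$.*

*Proof.* We have $(u+w)/2=a^e$ and $(u^2+w^2)/2=b^e$ with $a,b$ odd. Put $s=(u-w)/2$, which is coprime to $a$. Then $b^e+(-a^2)^e=s^2$. For $e\ge5$, (DM) gives $s=0$. For $e=3$, divide by $a^6$ and apply (E). ∎

If $0$ is preperiodic, then $c\in\mathbb Z$ by Lemma 1(1). Every $z$ with $|z|\ge\max(|c|,2)$ has $|f(z)|>|z|$, so its orbit is infinite. This forces $c\in\{0,-1\}$, and for these parameters $\operatorname{PrePer}(f,\mathbb Q)=\{0,\pm1\}$, with two periodic points. Assume from now on that $c\notin\{0,-1\}$.

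For rational preperiodic $x,y$, write $x/y=u/w$ in lowest terms. Condition $(*_\eta)$, over $\mathbb Q(\mu_d)$, says that $e\mid v(u-\eta w)$ for all finite $v\nmid d$. These places are unramified over $\mathbb Q$.

**Proof of (1).** Let $x\ne y$ be periodic. At any good prime, Lemma 2(1) shows that $x+y$ and $x^2+y^2$ are units, since they divide $(x^d-y^d)/(x-y)$. If 2 is good, it follows that $x\not\equiv y\pmod2$, so there are at most two periodic points.

Suppose 2 is bad. Give a periodic point $x$ an address consisting of the class of $2^{\nu_2}x$ in $(\mathbb Z/4)^\times$ and the classes of $p^{\nu_p}x$ in $\mathbb F_p^\times$ for the odd bad primes $p\mid d$. There are at most $2\prod_{p\mid d}(p-1)$ addresses.

Suppose $x\ne y$ share an address. Then $u,w$ are odd and $u\equiv w\pmod4$. No odd $p\mid d$ divides $u+w$ or $u^2+w^2$. For bad $p$ this holds because $u\equiv w\not\equiv0\pmod p$, and for good $p$ it follows from the first paragraph. Proposition 3(1) handles the primes not dividing $d$, so both integers are admissible. Lemma 9 gives $x=y$, a contradiction.

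**Proof of (2).** Let $d$ be a power of 2. By (1), there are at most two periodic points. We claim that $f(x)$ is periodic for every rational preperiodic $x$. This gives
$$\operatorname{PrePer}(f,\mathbb Q)=\pm\operatorname{Per}(f,\mathbb Q). \tag{6.1}$$

If the claim fails for $x$, choose $y$ by Proposition 3(2). Then $uw\ne0$, $u\ne\pm w$, and the integers $u+w$, $u-w$ and $u^2+w^2$ are admissible.

If $u$ and $w$ are both odd, change the sign of $u$ if necessary so that $u\equiv w\pmod4$. This contradicts Lemma 9.

Otherwise $u+w=a^e$, $u-w=b^e$ and $u^2+w^2=s^e$, with $a,b,s$ odd and pairwise coprime. Then $(a^2)^e+(b^2)^e=2s^e$. By (DM), $a^2=b^2=1$, so $uw=0$. This contradiction proves (6.1).

The bounds are attained by $z^4-15561/10^4$, which fixes $13/10$ and $-9/10$.

**Proof of (3).** Let $d\ge8$ be a power of 2, and suppose $x\ne y$ are periodic. By Proposition 3(1), $u^2\ne w^2$, and both $u^2+w^2$ and $u^4+w^4$ are admissible.

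If $u,w$ are both odd, this contradicts Lemma 9 applied to $(u^2,w^2)$. Otherwise $u^4+(w^2)^2$ is an $e$-th power, contradicting (BEN). So there is at most one periodic point. It must be fixed, and (6.1) completes the proof. ∎
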